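\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage{parskip}
\usepackage[shortlabels]{enumitem}
\usepackage{tikz-cd}
\usepackage[colorlinks]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Qbar}{\overline{\mathbb{Q}}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Mor}{Mor}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\NS}{NS}
\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title{Torsors and Brauer classes that vanish modulo almost all primes}
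\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that reduction modulo primes does not detect transcendental Brauer classes, or torsors under abelian varieties over function
fields. For example, we write down a curve of genus one over $\QQ(t)$ that has no point over $\CC(t)$, but has a point over
$\FF_{p^2}(t)$ for every prime $p\geq 5$. We determine exactly which abelian varieties over $\Qbar$ satisfy this local to global
principle: they are those with complex multiplication. The counterexamples are made by gluing copies of an abelian variety along its
torsion, in such a way that the new endomorphisms of any reduction undo the gluing. We also prove that the principle holds for the
Brauer groups of all K3 surfaces and abelian surfaces.
\end{abstract}

\maketitle

\section{Introduction}
Let $X$ be a smooth projective variety over $\Qbar$ and let $\alpha$ be a class in its Brauer group. Reducing $X$ at a place $w$ can
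create new divisor classes, and a new divisor class can kill $\alpha$. Indeed, if $X$ has good reduction $X_w$ at $w$ and $n$ is
invertible there, the Kummer sequence gives a diagram with exact rows
\begin{equation}\label{kummer}
\begin{tikzcd}
0 \arrow[r] & \NS(X)/n \arrow[r] \arrow[d] & H^2(X,\mu_n) \arrow[r] \arrow{d}{\cong} & \Br(X)[n] \arrow[r] \arrow[d] & 0 \\
0 \arrow[r] & \NS(X_w)/n \arrow[r] & H^2(X_w,\mu_n) \arrow[r] & \Br(X_w)[n] \arrow[r] & 0
\end{tikzcd}
\end{equation}
whose right hand arrow we write as $\alpha\mapsto\alpha_w$. Frei, Hassett and V\'arilly-Alvarado \cite{FHV} raised the problem of
describing the set of places at which a Brauer class vanishes. They proved that it contains a set of positive density when $X$ is a K3
surface whose transcendental Hodge structure has odd dimension over a totally real endomorphism field. This paper is about the most
basic question in the other direction. If $\alpha_w=0$ for almost all $w$, must $\alpha$ be zero? As far as we know, this has been open.

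There are good reasons to expect a positive answer. It is immediate from \eqref{kummer} when the Picard rank of $X$ is preserved in
infinitely many characteristics. There are varieties whose Picard rank jumps at every place, and Charles \cite{Charles} has determined
the K3 surfaces with this property. But even then the new classes are expected to move with $w$. The Tate conjecture, which for divisors
on abelian varieties is a theorem of Faltings, implies that a class in $H^2(X,\QQ_\ell(1))$ which is algebraic at almost all places is
algebraic. One can ask the same question about a torsor under an abelian variety over the function field of a curve, and about an
extension of abelian varieties. We will see that in each case the answer is negative, and that complex multiplication decides when.

We call a Brauer class, a torsor or an extension over $\Qbar$ \emph{evanescent} if its reduction at almost every place is trivial.
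For a torsor this means that the reduction has a rational point, and for an extension it means that the reduction splits. Our main
result is the following.

\begin{thm}\label{main}
For a nonzero abelian variety $A$ over $\Qbar$ the following are equivalent.
\begin{enumerate}
\item $A$ has complex multiplication.
\item Every evanescent extension $0\to A\to B\to A'\to 0$ of abelian varieties over $\Qbar$ is split.
\item For every curve $C$ over $\Qbar$, every evanescent $A$-torsor over $\Qbar(C)$ has a rational point.
\item On every abelian variety isogenous to a power of $A$, every evanescent Brauer class is zero.
\end{enumerate}
\end{thm}

The theorem is unconditional. In particular it does not use the Mumford--Tate conjecture. For elliptic curves the construction in the
proof gives examples over $\QQ$, and examples of every order.

\begin{cor}\label{elliptic}
Let $E$ be the elliptic curve $y^2=x(x-3)(x-4)$.
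\begin{enumerate}
\item There is an extension $0\to E\to B\to A'\to 0$ of abelian varieties over $\QQ$, with $\dim A'=3$, which does not split over $\CC$
and splits over $\FF_p$ for every $p\geq5$. The group $\Br((A'\times E)_{\Qbar})$ contains a class of order $2$ that vanishes at every
place not above $2$ or $3$.
\item For every $n\geq 2$ there is a smooth projective curve $C$ over $\Qbar$ such that the surface $C\times E$ has an evanescent Brauer
class of order $n$.
\end{enumerate}
\end{cor}

The phenomenon already occurs in a pencil of intersections of two quadrics.

\begin{thm}\label{pencil}
The curve of genus one $Y\subset\PP^3$ over $\QQ(t)$ defined by
\[ (13t^4+34t^2+13)z_1^2=(13t^4-6t^2+13)z_2^2+3z_0^2=(13t^4+154t^2+13)z_3^2+4z_0^2 \]
has no point over $\CC(t)$, and has a point over $\FF_{p^2}(t)$ for every prime $p\geq5$.
\end{thm}

The idea behind these examples is as follows. The Picard rank of a reduction depends only on the rational Galois representation, while
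the vanishing of a Brauer class depends on a lattice inside it. For abelian varieties we are free to choose the lattice. We choose it
using the matrices on $A[n]$ that are orthogonal to $\End(A)$ under the trace form. These matrices are stable under $\End(A)$. However,
if $A$ is simple without complex multiplication and $n$ is suitably chosen, then they generate the whole matrix ring over the
endomorphism ring of any good reduction of characteristic prime to $n$.

Several ingredients come from elsewhere. Gluing abelian varieties along torsion to exhibit a torsor is the construction behind
visibility \cite{CM}. Matrices of trace zero were used by Jossen and Perucca \cite{JP} to disprove a different local to global
principle, for linear dependence of points. The three rational points that enter the proof of theorem \ref{pencil} are found by the
method of Rubin and Silverberg \cite{RS}.

The last section returns to the surfaces of \cite{FHV}. For these the principle does hold, even when the Picard rank jumps at every
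place.

\begin{thm}\label{k3}
Let $X$ be a K3 surface or an abelian surface over $\Qbar$ and let $\alpha\in\Br(X)$ be nonzero. Then $X$ has a model over a number
field $K$ such that $\alpha_w\neq0$ for all $w$ above a set of primes of $K$ of positive density.
\end{thm}

\subsection{Questions}
The evanescent classes form a subgroup of $\Br(X)$. Corollary \ref{elliptic} shows that its exponent is not bounded as $X$ ranges over
surfaces. We do not know whether it is always finite. In view of theorem \ref{k3}, it would also be interesting to find the least
geometric genus of a surface for which it is nonzero.

Theorem \ref{main} concerns constant abelian varieties, and the Jacobian of the curve in theorem \ref{pencil} is a quadratic twist of a
constant one. This is essential to our method, which uses the Frobenius endomorphism to produce points. Is there a nontrivial evanescent
torsor under an elliptic curve with nonconstant $j$-invariant?

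\subsection{Terminology}
We regard $\Qbar$ as a subfield of $\CC$. A \emph{place} is a finite place $w$ of $\Qbar$. We write $\mathcal{O}_w$ for its valuation
ring and $k_w$ for its residue field, which is an algebraic closure of some $\FF_p$. \emph{Almost all} places means all places outside
finitely many residue characteristics.

A finite collection of varieties and morphisms over $\Qbar$ has a model over $\mathcal{O}_K[1/N]$ for some number field $K$, and two
models agree after enlarging $K$ and $N$. So the reduction $X_w$, a variety over $k_w$, is well defined for almost all $w$. In the same
way a torsor over $\Qbar(C)$ spreads out over an open subset of $C$, and has a reduction over $k_w(C_w)$ for almost all $w$. Curves are
smooth, projective and connected. An abelian variety $A$ has \emph{complex multiplication} if $\End(A)\otimes\QQ$ contains a
commutative semisimple algebra of dimension $2\dim A$. This holds if and only if it holds for each simple isogeny factor of $A$.

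\section{Extensions, torsors and Brauer classes}
\subsection{Notation}
For abelian varieties $A$ and $A'$ over $\Qbar$, we write $\Ext^1(A',A)$ for the group of extensions $0\to A\to B\to A'\to0$. Such an
extension makes $B$ an $A$-torsor over $A'$. Every morphism of abelian varieties is a homomorphism followed by a translation, so this
torsor has a section if and only if the extension splits.

Let $X$ be a connected smooth projective variety and $A$ an abelian variety over an algebraically closed field in which $n$ is
invertible. Let $A^\vee$ be the dual abelian variety, so that $A[n]=H^1(A^\vee,\mu_n)$. The cohomology of $A^\vee$ is free over
$\ZZ/n$, so the K\"unneth formula gives an injection
\[ \kappa\colon H^1(X,A[n])=H^1(X,\ZZ/n)\otimes H^1(A^\vee,\mu_n)\longrightarrow H^2(X\times A^\vee,\mu_n). \]
For $\xi\in H^1(X,A[n])$ let $\beta(\xi)\in\Br(X\times A^\vee)$ be the image of $\kappa(\xi)$, and let $Y(\xi)$ be the $A$-torsor over
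$X$ induced by $\xi$. Both are additive in $\xi$. Both commute with reduction at places of good reduction not dividing $n$.

\subsection{Comparing the three notions}
The first lemma is standard.

\begin{lem}\label{brauer}
We have $\beta(\xi)=0$ if and only if $Y(\xi)\to X$ has a section.
\end{lem}
\begin{proof}
Fix a point $x_0\in X$. Let $\nu\in H^1(A,A[n])$ be the class of multiplication by $n$. In the exact sequence
\[ \Mor(X,A)\to H^1(X,A[n])\to H^1(X,A) \]
the first map is $f\mapsto f^*\nu$, and it kills constant morphisms. So $Y(\xi)$ has a section if and only if $\xi=f^*\nu$ for some $f$
with $f(x_0)=0$. Up to a sign, $\kappa(\nu)$ is the first Chern class of the Poincar\'e bundle $\mathcal{P}$ on $A\times A^\vee$. Thus
$\kappa(f^*\nu)=\pm c_1((f\times1)^*\mathcal{P})$, and $\beta(f^*\nu)=0$.

Conversely suppose that $\kappa(\xi)=c_1(\mathcal{L})$. The class $\kappa(\xi)$ restricts to zero on $X\times\{0\}$ and on
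$\{x_0\}\times A^\vee$. So we may divide $\mathcal{L}$ by the pullbacks of its restrictions to these two subvarieties without changing
its Chern class modulo $n$. It is then trivial on both, and hence has the form $(f\times1)^*\mathcal{P}$. Since $\kappa$ is injective,
$\xi=(\pm f)^*\nu$.
\end{proof}

To pass from extensions to torsors over curves we use a specialization theorem \cite[Cor.\ 1.5]{Noot}. It says that an abelian scheme
over a smooth irreducible variety over $\Qbar$ has a fiber over a $\Qbar$-point with the same endomorphism ring as the geometric generic
fiber.

\begin{lem}\label{curve}
Let $A$ and $A'$ be abelian varieties over $\Qbar$ with $\dim A'\geq2$. There is a curve $C\subset A'$ over $\Qbar$ such that an
extension $0\to A\to B\to A'\to0$ splits whenever $B\times_{A'}C\to C$ has a section.
\end{lem}
\begin{proof}
Let $S\subset A'$ be a smooth surface cut out by general hyperplane sections, so that $H_1(S,\ZZ)=H_1(A',\ZZ)$. Choose a Lefschetz pencil
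on $S$ defined over $\Qbar$. Let $(C_u)_{u\in U}$ be its smooth members and $J\to U$ their relative Jacobian. The map
$H_1(C_u,\ZZ)\to H_1(S,\ZZ)$ is surjective, and its kernel is generated by the vanishing cycles \cite[Lem.\ 2.26]{Voisin}.

Apply the specialization theorem to $J\times A\times A'$ to get a point $u\in U(\Qbar)$, and put $C=C_u$. Every homomorphism
$J_u\to A\times A'$ extends over a finite \'etale cover of $U$. The map that it induces on $H_1$ is therefore invariant under a subgroup
of finite index in $\pi_1(U(\CC),u)$. The same is true of homomorphisms $J_u\to B$, because $B$ is isogenous to $A\times A'$.

A section of $B\times_{A'}C\to C$ is a lift $C\to B$ of the inclusion. It induces a homomorphism $J_u\to B$, and so a map
$\varphi\colon H_1(C,\ZZ)\to H_1(B,\ZZ)$. Let $\delta$ be a nonzero vanishing cycle. By the Picard--Lefschetz formula, $\varphi$ is
invariant under $x\mapsto x+m\langle x,\delta\rangle\delta$ for some $m\neq0$. Hence $\varphi(\delta)=0$. It follows that $\varphi$
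factors through a morphism of integral Hodge structures $H_1(A',\ZZ)\to H_1(B,\ZZ)$, which is a section of the projection. This gives a
splitting over $\CC$, and all homomorphisms $A'\to B$ are defined over $\Qbar$.
\end{proof}

\subsection{Places with no new homomorphisms}
Let $J$ and $A$ be abelian varieties over $\Qbar$ with good reduction at a place $w$ above $p$. The reduction map
$\Hom(J,A)\to\Hom(J_w,A_w)$ is injective. Its cokernel has no $\ell$-torsion for $\ell\neq p$, since a homomorphism whose reduction kills
$J_w[\ell]$ also kills $J[\ell]$. We say that $w$ is \emph{faithful} for $(J,A)$ if the two groups have the same rank. The cokernel is
then a finite $p$-group.

\begin{lem}\label{detect}
Let $Y$ be an $A$-torsor over $\Qbar(C)$. There is an abelian variety $J$ over $\Qbar$ such that, for almost all $w$, if $w$ is faithful
for $(J,A)$ and $Y_w$ has a rational point, then $Y$ has a rational point.
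\end{lem}
\begin{proof}
Choose a Galois cover of curves $C'\to C$, with group $\Delta$, such that $Y$ has a point over $\Qbar(C')$. Put $J=\Jac(C')$ and
$\mathcal{M}=\Mor(C',A)$. Then $Y$ is given by a class in $H^1(\Delta,\mathcal{M})$. For almost all $w$ these data have good reduction,
$p$ does not divide $n=|\Delta|$, and $C'_w\to C_w$ is Galois with group $\Delta$. Moreover $Y_w$ is given by the image of our class in
$H^1(\Delta,\mathcal{M}_w)$, where $\mathcal{M}_w=\Mor(C'_w,A_w)$. It suffices to show that
$H^1(\Delta,\mathcal{M})\to H^1(\Delta,\mathcal{M}_w)$ is injective when $w$ is faithful.

A base point on $C'$ identifies the reduction map $r\colon\mathcal{M}\to\mathcal{M}_w$, as a map of abelian groups, with
\[ A(\Qbar)\oplus\Hom(J,A)\longrightarrow A_w(k_w)\oplus\Hom(J_w,A_w). \]
The map $A(\Qbar)\to A_w(k_w)$ is a surjection of divisible groups and is bijective on $n$-torsion. By the snake lemma, multiplication
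by $n$ is bijective on $\ker r$. So $\ker r$ has no cohomology in positive degree, and
$H^1(\Delta,\mathcal{M})=H^1(\Delta,r(\mathcal{M}))$. The kernel of $H^1(\Delta,r(\mathcal{M}))\to H^1(\Delta,\mathcal{M}_w)$ is a
quotient of $(\operatorname{coker}r)^\Delta$, which is a $p$-group. It is also killed by $n$, so it is zero.
\end{proof}

\section{Abelian varieties}
\subsection{Facts about abelian varieties}
We collect the results that we use. We write $V_\ell$ for the rational Tate module.

\begin{thm}[Tate \cite{Tate}, Faltings \cite{Faltings}]\label{tf}
Let $J$ and $A$ be abelian varieties over a finite field or a number field $k$, and let $\ell\neq\operatorname{char}k$. The Galois
representation $V_\ell A$ is semisimple, and $\Hom_k(J,A)\otimes\QQ_\ell$ is the space of Galois equivariant maps
$V_\ell J\to V_\ell A$. If $k$ is finite, then $A$ has complex multiplication.
\end{thm}

By Weil's theorem, each eigenvalue $\lambda$ of Frobenius on an abelian variety over $\FF_p$ is an algebraic integer whose complex
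conjugates all have absolute value $\sqrt p$. In particular $p/\lambda$ is an algebraic integer as well.

Now let $A$ be defined over a number field $K$, and let $L\subset\End_K(A)\otimes\QQ$ be a commutative semisimple algebra of dimension
$2\dim A$. Then $V_\ell A$ is free of rank one over $L\otimes\QQ_\ell$, and Galois acts through $(L\otimes\QQ_\ell)^\times$. The
Frobenius endomorphism of any good reduction of $A$ lies in $L$. For these facts see \cite[\S\S4, 6]{ST}.

Finally, we often enlarge $K$ so that Galois acts trivially modulo $\ell^2$ on a given $\ZZ_\ell$-lattice. The eigenvalues of Galois
elements, and their ratios, are then congruent to $1$ modulo $\ell^2$. None of them is a root of unity other than $1$.

\subsection{Homomorphisms to a variety with complex multiplication}
In the next proposition $J$ is arbitrary. This matters because the Jacobian in lemma \ref{detect} is not under our control.

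\begin{prop}\label{faithful}
Let $J$ and $A$ be abelian varieties over $\Qbar$, and suppose that $A$ has complex multiplication. Then there are places of
arbitrarily large residue characteristic that are faithful for $(J,A)$.
\end{prop}
\begin{proof}
Fix a prime $\ell$ and a number field $K$ over which $J$, $A$ and all endomorphisms of $J\times A$ are defined. Let $L$ be as above. Put
$V_J=V_\ell J\otimes\Qbar_\ell$ and $V_A=V_\ell A\otimes\Qbar_\ell$. Let $\Gamma$ be the image of Galois in
$\mathrm{GL}(V_J\oplus V_A)$ and let $G$ be its Zariski closure. After enlarging $K$, we may assume that $G$ is connected and that
$\Gamma$ is trivial modulo $\ell^2$. By theorem \ref{tf} the group $G$ is reductive, and
\[ \Hom(J,A)\otimes\Qbar_\ell=\Hom_G(V_J,V_A). \]
Moreover $V_A$ is a direct sum of characters of $G$.

Let $N$ be the number of distinct weights of a maximal torus of $G$ on $V_J\oplus V_A$. The elements of $G$ with $N$ distinct
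eigenvalues form a nonempty Zariski open set, which meets $\Gamma$. By Chebotarev's theorem it contains the Frobenius element $\pi$ of a
place $w$ of good reduction, lying above a prime of $K$ with residue field $\FF_p$. We can take $p$ as large as we like. In particular
we can take it unramified in the Galois closure of the factors of $L$. We show that $w$ is faithful.

The element $\pi$ is semisimple, so it lies in a maximal torus $T$ of $G$. Distinct weights of $T$ take distinct values on $\pi$. They
also take distinct values on every positive power of $\pi$, because $\Gamma$ is trivial modulo $\ell^2$. Theorem \ref{tf} now gives
\[ \Hom(J_w,A_w)\otimes\Qbar_\ell=\Hom_T(V_J,V_A). \]
So we must prove the following. If $\chi$ is a character of $G$ occurring in $V_A$, and $U$ is an irreducible constituent of $V_J$
having $\chi|_T$ as a weight, then $U\cong\chi$.

Let $d=\dim U$. The center of $G$ lies in $T$ and acts on $U$ by scalars, so it acts through $\chi$. Hence $\det(U)\chi^{-d}$ is a
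character of the adjoint group of $G$, and is trivial. If $\lambda_1,\dots,\lambda_d$ are the eigenvalues of $\pi$ on $U$ and
$\lambda=\chi(\pi)$, we obtain
\begin{equation}\label{det}
\lambda_1\cdots\lambda_d=\lambda^d.
\end{equation}
Let $v$ be any $p$-adic valuation of the number field $\QQ(\lambda_1,\dots,\lambda_d)$, normalized by $v(p)=1$. By Weil's theorem
$0\leq v(\lambda_i)\leq1$. The number $\lambda$ is one of the $\lambda_i$. It is also an eigenvalue of an element of $L$, so it lies in a
field unramified at $p$. Therefore $v(\lambda)$ is $0$ or $1$. In either case \eqref{det} forces $v(\lambda_i)=v(\lambda)$ for all $i$.

Thus $\lambda_i/\lambda$ is a unit at every finite place, and its complex conjugates all have absolute value $1$. By Kronecker's theorem
it is a root of unity, and hence it equals $1$. By the choice of $\pi$, the only weight of $U$ is $\chi|_T$. An irreducible
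representation of a connected reductive group with a single weight has dimension one, so $U\cong\chi$.
\end{proof}

\section{The gluing construction}\label{gluing}
In this section $A$ is an abelian variety over $\Qbar$ without complex multiplication, $n\geq2$ is an integer, and one of the following
holds.
\begin{enumerate}[I.]
\item $A$ is an elliptic curve, and $n$ is arbitrary.
\item $A$ is simple, and $n=\ell$ is a prime such that $\End(A)/\ell$ is a semisimple ring.
\end{enumerate}
The condition in case II holds for every $\ell$ that does not divide the discriminant of the trace form of $\End(A)$.

Let $M$ be the ring of endomorphisms of the abelian group $A[n]$. It is a matrix ring over $\ZZ/n$, and the pairing
$(x,y)\mapsto\tr(xy)$ on it is perfect. Consequently $H^{\perp\perp}=H$ for every subgroup $H\subset M$. An endomorphism of $A$ that
kills $A[n]$ is divisible by $n$, so $R=\End(A)/n$ is a subring of $M$. Let $w$ be a place of good reduction not dividing $n$. Then
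$A[n]=A_w[n]$, and in the same way $R_w=\End(A_w)/n$ is a subring with $R\subset R_w\subset M$. Put
\[ W=R^\perp=\{m\in M\colon \tr(rm)=0\text{ for all }r\in R\}. \]
In case I this is the group of matrices of trace zero. We write $R_wW$ for the left $R_w$-module generated by $W$.

\begin{lem}\label{key}
We have $RW=W\neq M$, and $R_wW=M$ for every place $w$ of good reduction not dividing $n$.
\end{lem}
\begin{proof}
The first statement holds because $R$ is a nonzero ring. For the second, put $I=(R_wW)^\perp$. We need to show that $I=0$. Since
$W^\perp=R$, we have
\[ I=\{x\in M\colon xR_w\subset R\}. \]
This is a two sided ideal of $R$ and a right ideal of $R_w$.

In case I we have $R=\ZZ/n$. By theorem \ref{tf} the ring $\End(A_w)$ has rank at least two, so it has a $\ZZ$-basis beginning with
$1,\phi$. If $x\in I$ then $x\in\ZZ/n$ and $x\phi\in\ZZ/n$, which gives $x=0$.

In case II suppose that $I\neq0$. Since $R$ is semisimple, $I=\bar eR$ for an idempotent $\bar e\neq0$. As $I$ is a right ideal of $R_w$,
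we get $\bar eR_w=\bar eR$. Lift $\bar e$ to an idempotent $e\in\End(A)\otimes\ZZ_\ell$. By Nakayama's lemma
\begin{equation}\label{idem}
e(\End(A_w)\otimes\ZZ_\ell)=e(\End(A)\otimes\ZZ_\ell).
\end{equation}
Now $D=\End(A)\otimes\QQ$ is a division algebra, so $\End(A_w)\otimes\QQ$ is a free left $D$-module, say of rank $s$. The
$\ZZ_\ell$-rank of the left side of \eqref{idem} is $s$ times that of the right side. Hence $s=1$ and $\End(A_w)\otimes\QQ=D$. But
$A_w$ has complex multiplication by theorem \ref{tf}, and $A$ does not. This is a contradiction.
\end{proof}

Choose generators $m_1,\dots,m_r$ of the abelian group $W$, with $r\geq3$. Choose also $m_0\in M$ whose class in $M/W$ has order $n$. In
case I any matrix of trace $1$ will do, and in case II any matrix outside $W$. The map $(m_1,\dots,m_r)\colon A[n]\to A[n]^r$ is
injective, since lemma \ref{key} expresses the identity as $\sum h_im_i$ with $h_i\in M$. Define
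\[ B=(A\times A^r)/(m_0,m_1,\dots,m_r)A[n],\qquad A'=A^r/(m_1,\dots,m_r)A[n]. \]
By this injectivity, the inclusion of the first factor gives an extension
\[ \varepsilon\colon\quad 0\to A\to B\to A'\to0. \]
Let $\xi\in H^1(A',A[n])$ be the image under $-m_0$ of the class of the $A[n]$-torsor $A^r\to A'$. By construction $B\to A'$ is the
torsor $Y(\xi)$. All of this can be done over $\mathcal{O}_w$ when $w$ is a place of good reduction not dividing $n$.

\begin{prop}\label{extension}
The extension $\varepsilon$ has order $n$ in $\Ext^1(A',A)$. Its reduction splits at every place of good reduction not dividing $n$.
\end{prop}
\begin{proof}
The multiple $j\varepsilon$ is obtained by replacing $m_0$ with $jm_0$. A splitting of it is the same as a homomorphism
\[ A\times A^r\to A,\qquad (a,a_1,\dots,a_r)\mapsto a-\sum_{i=1}^rh_i(a_i) \]
that kills $(jm_0,m_1,\dots,m_r)A[n]$. So $j\varepsilon$ splits if and only if $jm_0=\sum h_im_i$ in $M$ for some $h_i\in\End(A)$. This
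says that $jm_0\in RW=W$, which happens if and only if $n$ divides $j$. The same argument over $k_w$ shows that $\varepsilon_w$ splits if
and only if $m_0\in R_wW$, and this holds by lemma \ref{key}.
\end{proof}

\section{Proof of the main theorem}
\begin{proof}[Proof of theorem \ref{main}]
Suppose first that $A$ has complex multiplication. Statement (3) follows from lemma \ref{detect} and proposition \ref{faithful}.

For (2), let $0\to A\to B\to A'\to0$ be evanescent, and let $\mathfrak{a}$ be the image of the restriction map $\Hom(B,A)\to\End(A)$. By
Poincar\'e reducibility, $\mathfrak{a}$ contains an integer $N\geq1$. Choose a place $w$ above a prime $p\nmid N$, such that $w$ is
faithful for $(B,A)$ and the extension splits at $w$. A retraction $B_w\to A_w$ lifts to $\Qbar$ after multiplication by some $p^k$, so
$p^k\in\mathfrak{a}$. Hence $1\in\mathfrak{a}$ and the extension splits.

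For (4), let $X$ be isogenous to a power of $A$, and let $\alpha\in\Br(X)[n]$ be evanescent. The dual $X^\vee$ has complex
multiplication. So we can choose $w$ above a prime $p\nmid n$, such that $w$ is faithful for $(X,X^\vee)$ and $\alpha_w=0$. The
N\'eron--Severi group of an abelian variety is the group of symmetric homomorphisms to its dual. A lift of a symmetric homomorphism is
symmetric, so the cokernel of $\NS(X)\to\NS(X_w)$ is a finite $p$-group. Thus the left hand arrow of \eqref{kummer} is surjective. The
right hand arrow is therefore injective, and $\alpha=0$.

Now suppose that $A$ does not have complex multiplication. Then $A$ is isogenous to $A_0\times A_1$, with $A_0$ simple and without
complex multiplication. Choose homomorphisms $i\colon A_0\to A$ and $q\colon A\to A_0$ such that $qi$ is an integer $N\geq1$. Choose a
prime $\ell\nmid N$ with $\End(A_0)/\ell$ semisimple. Case II of proposition \ref{extension} gives an abelian variety $A'$ isogenous to
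$A_0^r$ and an evanescent class $\varepsilon\in\Ext^1(A',A_0)$ of order $\ell$.

The pushout $i_*\varepsilon\in\Ext^1(A',A)$ is evanescent. It is nonzero because $q_*i_*\varepsilon=N\varepsilon$. So (2) fails. Restrict
the torsor underlying $i_*\varepsilon$ to the curve $C\subset A'$ of lemma \ref{curve}. The result has no section, while almost all of
its reductions have one. A rational point of its generic fiber would extend to a section by properness, so (3) fails.

Finally, let $\xi\in H^1(A',A_0[\ell])$ be the class attached to $\varepsilon$ in section \ref{gluing}. Lemma \ref{brauer}, applied over
$\Qbar$ and over $k_w$, shows that $\beta(\xi)\in\Br(A'\times A_0^\vee)$ is nonzero and evanescent. The variety
$X=A'\times A_0^\vee\times A_1^{r+1}$ is isogenous to $A^{r+1}$. The pullback of $\beta(\xi)$ to $X$ is evanescent, and it is nonzero
because the projection $X\to A'\times A_0^\vee$ has a section. So (4) fails.
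\end{proof}

\begin{proof}[Proof of corollary \ref{elliptic}]
The curve $E$ has good reduction at every $p\geq5$. Its $j$-invariant $2^4\cdot13^3/3^2$ is not an integer, so $E$ does not have complex
multiplication and we are in case I.

For (1) take $n=2$ and $r=3$. The points of $E[2]$ are rational, so the construction is defined over $\QQ$ and extends over $\ZZ[1/6]$.
The Frobenius endomorphism of $E_{\FF_p}$ has degree $p$, so it is not an integer. Hence the ring of endomorphisms defined over $\FF_p$
already has rank at least two. The proof of lemma \ref{key} applies to this ring and gives
\begin{equation}\label{overFp}
\End_{\FF_p}(E_{\FF_p})\cdot W=M\qquad\text{for all }p\geq5.
\end{equation}
As in proposition \ref{extension}, the extension splits over $\FF_p$ and not over $\CC$. By lemma \ref{brauer}, the class $\beta(\xi)$ on
$A'\times E$ has the stated properties.

For (2) apply the construction with the given $n$, and take $C\subset A'$ as in lemma \ref{curve}. By lemmas \ref{brauer} and
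\ref{curve}, $j\beta(\xi|_C)=0$ if and only if $j\varepsilon=0$. So $\beta(\xi|_C)\in\Br(C\times E)$ has order $n$. It is evanescent
because $\varepsilon$ is.
\end{proof}

\section{A pencil of curves of genus one}
We keep the curve $E$, with equation $y^2=f(x)=x(x-3)(x-4)$, and we take $n=2$. Thus $M$ is the ring of $2\times2$ matrices over
$\FF_2$, and its unit group is $S_3$. The identity and any two transpositions form a basis of $W$. A $3$-cycle has trace $1$ and lies
outside $W$. We will realize this basis by three points on a quadratic twist of $E$. Following \cite{RS}, the points come from
M\"obius transformations that permute the roots of $f$.

\begin{proof}[Proof of theorem \ref{pencil}]
Write
\[ q_0=13t^4+154t^2+13,\qquad q_3=13t^4+34t^2+13,\qquad q_4=13t^4-6t^2+13. \]
Modulo $5$ these polynomials are equal, and $z_0=0$, $z_1=z_2=z_3=1$ is a point of $Y$. Modulo $13$ they are nonzero multiples of $t^2$.
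Then $Y$ is isomorphic to a smooth curve of genus one defined over $\FF_{13}$, and every such curve has a rational point.

From now on let $k$ be $\CC$, or $\FF_{p^2}$ with $p\neq2,3,5,13$, and put $F=k(t)$. Every element of the prime field is a square in $k$.
Put $s=q_0/(40t^2)$. Then
\begin{equation}\label{squares}
s-3=\frac{q_3}{40t^2},\quad s-4=\frac{q_4}{40t^2},\quad 5s-16=\frac{13(t^2+1)^2}{8t^2},\quad 2s-9=\frac{13(t^2-1)^2}{20t^2}.
\end{equation}
In particular $5s-16$ and $2s-9$ are squares in $F$. Let $d=f(s)$, and let $E^d$ be the elliptic curve $dy^2=f(x)$ over $F$.

We recall $2$-descent on $E^d$, see \cite[Ch.\ X, \S1]{Silverman}. We have $E^d[2]=E[2]$, and $H^1(F,E[2])$ is the group of triples
$(u_0,u_3,u_4)$ in $F^\times/F^{\times2}$ with product $1$. The ring $M$ acts on this group, and $S_3$ acts by permuting the
coordinates. The connecting map $\delta\colon E^d(F)\to H^1(F,E[2])$ has kernel $2E^d(F)$, and for $y\neq0$ it is given by
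\[ \delta(x,y)=\bigl(dx,\ d(x-3),\ d(x-4)\bigr). \]
The three points of order $2$ map to $(1,d,d)$, $(d,1,d)$ and $(d,d,1)$. A triple lies in the image of $\delta$ if and only if the curve
\[ u_0z_1^2=u_3z_2^2+3dz_0^2=u_4z_3^2+4dz_0^2 \]
has an $F$-point. Put $a_e=d(s-e)$ for $e=0,3,4$, and let $\eta=(a_0,a_3,a_4)$. By \eqref{squares}, the curve attached to
$(a_3,a_4,a_0)$ is isomorphic to $Y$ over $F$. This triple is $m_0\eta$ for a $3$-cycle $m_0$. So we have to decide whether $m_0\eta$
lies in the image of $\delta$.

The point $P_1=(s,1)$ has $\delta(P_1)=\eta$. Define $x_2,x_3\in F$ by the first column below. The other two columns follow.
\begin{align*}
x_2&=\frac{16(s-3)}{5s-16}, & x_2-3&=\frac{s}{5s-16}, & x_2-4&=\frac{-4(s-4)}{5s-16},\\
x_3&=\frac{9(s-4)}{2s-9}, & x_3-3&=\frac{3(s-3)}{2s-9}, & x_3-4&=\frac{s}{2s-9}.
\end{align*}
Multiplying along each row shows that $f(x_2)/d$ and $f(x_3)/d$ are squares. So $x_2$ and $x_3$ are the first coordinates of points
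$P_2,P_3\in E^d(F)$, and
\[ \delta(P_2)=(a_3,a_0,a_4),\qquad\delta(P_3)=(a_4,a_3,a_0). \]
Thus $\delta(P_i)=m_i\eta$, where $m_1$ is the identity and $m_2,m_3$ are distinct transpositions. These form a basis of $W$.

Suppose that $k=\FF_{p^2}$. By \eqref{overFp} there are endomorphisms $h_i$ of $E$ over $k$ with $m_0=\sum h_im_i$. They commute with
$-1$, so they act on $E^d$, compatibly with $\delta$. Hence $\delta(\sum h_iP_i)=m_0\eta$, and $Y$ has an $F$-point.

Now suppose that $k=\CC$. The polynomials $q_0,q_3,q_4$ are squarefree and pairwise coprime. Modulo squares we have $a_0=q_3q_4$,
$a_3=q_0q_4$ and $d=q_0q_3q_4$, so these three classes are independent. Under the identification
$H^1(F,E[2])=E[2]\otimes F^\times/F^{\times2}$ we have
\[ M\eta=E[2]\otimes\langle a_0,a_3\rangle,\qquad\delta(E[2])=E[2]\otimes\langle d\rangle. \]
These spaces have dimensions $4$ and $2$ over $\FF_2$, and they meet in zero. So $W\eta\oplus\delta(E[2])$ is a subspace of dimension $5$
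in the image of $\delta$, and it does not contain $m_0\eta$. It is the whole image provided that $E^d(F)$ is finitely generated of rank
at most $3$, which we now prove.

Let $D$ be the curve with function field $F(\sqrt d)$. A point $(x,y)\in E^d(F)$ defines a morphism $(x,y\sqrt d)\colon D\to E$. This
gives a homomorphism $E^d(F)\to\Hom(\Jac(D),E)$ with kernel $E[2]$. By \eqref{squares}, the field $F$ is generated over $\CC(s)$ by the
square roots of $5s-16$ and $2s-9$. So $D$ is a $(\ZZ/2)^3$-cover of the $s$-line, and $\Jac(D)$ is isogenous to the product of the
Jacobians of the seven intermediate double covers. Three of these have genus $0$ and three have genus $1$. The last is the curve of
genus $2$
\[ H\colon\ y^2=s(s-3)(s-4)(5s-16)(2s-9). \]
Since $\End(E)=\ZZ$, each curve of genus $1$ contributes at most $1$ to the rank. It remains to show that $\Hom(\Jac(H),E)=0$.

For this we reduce modulo $7$. The curve $E$ becomes $y^2=x^3-2x$, which is supersingular because $7\equiv3\bmod4$. The curve $H$ has
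good reduction, and over $\overline{\FF}_7$ it becomes $y^2=s(s^2-1)(s^2-2)$. Write
\[ \bigl(s(s^4-3s^2+2)\bigr)^3=\sum c_js^j. \]
The Cartier--Manin matrix $(c_{7i-j})_{1\leq i,j\leq2}$ has entries $c_6=c_{12}=0$, $c_5=-36$ and $c_{13}=-9$. It is invertible modulo
$7$, so the reduction of $\Jac(H)$ is ordinary \cite{Yui}. An ordinary abelian variety has no nonzero homomorphism to a supersingular
elliptic curve. Reduction is injective on homomorphisms, so $\Hom(\Jac(H),E)=0$.
\end{proof}

\section{K3 surfaces}
Let $X$ be a K3 surface or an abelian surface over a number field $K\subset\CC$. Let $\Lambda=H^2(X(\CC),\ZZ(1))$, which is a unimodular
lattice, and let $T\subset\Lambda$ be the orthogonal complement of $\NS(X_{\Qbar})$. Let $\Gamma$ be the image of Galois in the
orthogonal group of $\Lambda_\ell=\Lambda\otimes\ZZ_\ell$. As in \cite{Charles} and \cite{FHV}, we control Frobenius elements by the
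following two results.

\begin{thm}[Zarhin \cite{Zarhin}]\label{zarhin}
The algebra $L$ of Hodge endomorphisms of $T_\QQ$ is a totally real field or a CM field. The intersection form on $T_\QQ$ is the trace
of an $L$-valued form $\psi$, which is symmetric in the first case and hermitian in the second. The Lie algebra $\mathfrak{h}$ of the
Hodge group of $T_\QQ$ is $\mathfrak{so}(T_\QQ,\psi)$ or $\mathfrak{u}(T_\QQ,\psi)$ respectively.
\end{thm}

\begin{thm}[Tankeev \cite{Tankeev}, Andr\'e \cite{Andre}, with \cite{Bogomolov}]\label{mt}
The Lie algebra of the $\ell$-adic Lie group $\Gamma$ is $\mathfrak{h}\otimes\QQ_\ell$, acting by zero on the N\'eron--Severi group.
\end{thm}

These are usually stated for K3 surfaces. They apply to an abelian surface through its Kummer surface, which has the same rational
transcendental cohomology.

\begin{proof}[Proof of theorem \ref{k3}]
After replacing $\alpha$ by a multiple, we may assume that it has prime order $\ell$. Choose a model of $X$ over a number field $K$ so
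large that $\Gamma$ is trivial modulo $\ell^2$. The cohomology of $X$ is torsion free, so by \eqref{kummer} the class $\alpha$ is
represented by some $b\in\Lambda$ outside $\NS(X)+\ell\Lambda$. Since $\NS(X)$ is primitive in the unimodular lattice $\Lambda$, we have
$\Lambda/\NS(X)=\Hom(T,\ZZ)$. Hence there is $c_0\in T$ with $(b,c_0)$ prime to $\ell$. Consider the set
\[ \Omega=\bigl\{g\in\Gamma\colon\ (b,c)\in\ZZ_\ell^\times\text{ for some }c\in\Lambda_\ell\cap(g-1)(\Lambda\otimes\QQ_\ell)\bigr\}. \]
It is open, because $(g-1)x$ depends continuously on $g$ for fixed $x$. It is stable under conjugation, because $\Gamma$ acts trivially
modulo $\ell$.

We claim that $\Omega$ is not empty. First we find $\theta\in\mathfrak{h}$ whose image contains $c_0$, using theorem \ref{zarhin}. If $L$
is a CM field, take for $\theta$ a nonzero totally imaginary element of $L$, which is invertible on $T_\QQ$. If $L$ is totally real, then
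$H^{2,0}(X)$ and $H^{0,2}(X)$ lie in the same eigenspace of $L$, so $\dim_LT_\QQ\geq2$. Choose $u\in T_\QQ$ independent of $c_0$ over $L$,
and put
\[ \theta(x)=\psi(u,x)c_0-\psi(c_0,x)u. \]
This lies in $\mathfrak{so}(T_\QQ,\psi)$. It takes the value $c_0$ on any $x$ with $\psi(u,x)=1$ and $\psi(c_0,x)=0$. In either case
theorem \ref{mt} shows that $g=\exp(\ell^k\theta)$ lies in $\Gamma$ for large $k$. For large $k$ the maps $g-1$ and $\theta$ have the
same image in $\Lambda\otimes\QQ_\ell$. So $g\in\Omega$, which proves the claim.

By Chebotarev's theorem there is a set of primes of $K$ of positive density, of good reduction and not dividing $\ell$, whose Frobenius
elements lie in $\Omega$. Let $w$ be a place above one of them, with Frobenius element $g$, and let $c$ be as in the definition of
$\Omega$. Identify $\Lambda_\ell$ with $H^2(X_w,\ZZ_\ell(1))$. Every divisor class on $X_w$ is fixed by some power $g^m$. No eigenvalue
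of $g$ is a root of unity other than $1$, so $1+g+\dots+g^{m-1}$ is invertible over $\QQ_\ell$, and the class is fixed by $g$ itself. As
$g$ is an isometry, the class is orthogonal to the image of $g-1$, and in particular to $c$. If $\alpha_w$ were zero, then $b$ would lie
in $\NS(X_w)\otimes\ZZ_\ell+\ell\Lambda_\ell$, and $(b,c)$ would be divisible by $\ell$. Hence $\alpha_w\neq0$.
\end{proof}

\end{document}
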